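\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\Res}{\mathcal R}
\newcommand{\m}{\mathsf m}
\newcommand{\RR}{\mathsf R}
\newcommand{\p}{\mathsf p}
\newcommand{\n}{\mathsf n}
\newcommand*{\bydef}{\overset{\rm def}{=}}
\newcommand*{\norm}[1]{\left\Vert #1\right\Vert}
\renewcommand*{\div}{\operatorname{div}}
\newcommand*{\supp}{\operatorname{supp}}
\newcommand*{\id}{\operatorname{Id}}

\title[Navier--Stokes--Maxwell with arbitrary data]{Global weak solutions of the three-dimensional Navier--Stokes--Maxwell system for arbitrary finite-energy data}
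\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-dimensional Navier--Stokes--Maxwell system with solenoidal Ohm's law has global weak solutions for every initial datum of finite energy. The velocity belongs to Leray's class, the electromagnetic field is continuous in $L^2$, and the current belongs to $L^2_tL^q_{\rm loc}$ for every $q<2$. The endpoint $q=2$, which a Leray solution would have, is not reached. The Lorentz force is defined through the Maxwell stress tensor, and the energy inequality holds, up to an arbitrarily small error, for a square-integrable part of the current.

We also show that every smooth, compactly supported, divergence-free field is a limit in $C_tH^s$, $s<\frac32$, of velocities of such solutions. Uniqueness thus fails even for zero data, and the exponent $\frac32$ is sharp. The proof is a convex integration scheme whose building blocks are thin beams of light.
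\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and state of the art}

We study the Cauchy problem in $\R^3$ for the incompressible Navier--Stokes--Maxwell (NSM) equations
\begin{equation}\label{NSM}
\begin{cases}
\begin{aligned}
&\partial_t u+u\cdot\nabla u=\nu\Delta u-\nabla p+j\times B, &\div u&=0,\\
&\tfrac1c\partial_tE-\nabla\times B=-j, &\div E&=0,\\
&\tfrac1c\partial_tB+\nabla\times E=0, &\div B&=0,\\
&j=\sigma\big(cE+\PP(u\times B)\big).
\end{aligned}
\end{cases}
\end{equation}
The unknowns are the velocity $u$ and the pressure $p$ of a conducting fluid, and the electromagnetic field $(E,B)$. The current $j$ is given by the solenoidal form of Ohm's law, in which $\PP$ is the Leray projector. The viscosity $\nu$, the conductivity $\sigma$ and the speed of light $c$ are positive constants. A derivation from kinetic theory is given in \cite{AS19}.

Smooth solutions satisfy
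\begin{equation}\label{energy}
\frac12\norm{(u,E,B)(t)}_{L^2}^2+\int_0^t\Big(\nu\norm{\nabla u}_{L^2}^2+\frac1\sigma\norm{j}_{L^2}^2\Big)\le\frac12\norm{(u_0,E_0,B_0)}_{L^2}^2 .
\end{equation}
For the Navier--Stokes equations, Leray \cite{L34} deduced from the corresponding bound that all data of finite energy generate a global weak solution. His argument does not apply to \eqref{NSM}, because \eqref{energy} makes neither factor of $j\times B$ compact. Whether large data of finite energy generate global solutions is a basic question in this theory; see \cite{AG20,AHH,HIS26}. We recall what is known, without distinguishing between \eqref{NSM} and the variant in which $\PP$ is omitted from Ohm's law.

\medskip
\noindent\textbf{The two-dimensional case.}
Masmoudi \cite{M10} solved the planar problem globally for $u_0\in L^2$ and $(E_0,B_0)\in H^s$, $s>0$. Ars\'enio and Gallagher \cite{AG20} made his bounds uniform in $c$. Both works rely on the fact that $H^1(\R^2)$ misses $L^\infty$ only by a logarithm.

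\medskip
\noindent\textbf{The three-dimensional case.}
Small data in $\dot H^{1/2}$ give a unique global solution \cite{IK11,GIM14}. Houamed, Ibrahim and Said-Houari \cite{HIS26} recently refined this theory and found the optimal decay rate, uniformly in $c$. Their paper is our starting point. Two results allow some large data. In \cite{AG20}, the velocity is arbitrary in $L^2$, but $(E_0,B_0)$ is small in $\dot H^s$ for some $s\in[\frac12,\frac32)$, by an amount that depends on the energy. In \cite{AHH}, the data are regular and axisymmetric, the velocity has no swirl, and $c$ is large. For general data, dissipative solutions are considered in \cite[Section 3.2]{AS19}. They are defined by a relative energy inequality and are not known to solve the equations. To our knowledge, no solution in the sense of distributions has been constructed for general large data, even smooth ones.

\medskip
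\noindent\textbf{Amplification and convex integration.}
Yu \cite{Y26} studied Maxwell's equations and Ohm's law with a prescribed velocity. He showed that velocities tending to zero in $L^2_tH^{3/2}$ can amplify vanishing initial wave packets to unit size along a light ray, so that the Lorentz force concentrates on that ray. We use the same amplification mechanism. In our problem, however, the initial data are fixed and the momentum equation has to be solved.

The iteration that solves it belongs to the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS09}. Wiedemann \cite{W11} used that method to obtain weak solutions of the Euler equations for all data, and it reached viscous fluids in \cite{BV19,CL22}. Our beams play the part of the Mikado flows of \cite{DS17}, concentrated as in \cite{MS18}.

\medskip
\noindent\textbf{Aim and contribution of the paper.}
In Theorem \ref{thm:existence} we construct global weak solutions of \eqref{NSM} for all data in $L^2$, with no assumption of smallness, symmetry or regularity. They have all the integrability that \eqref{energy} predicts, except that the current misses $L^2$ by an arbitrarily small amount in the exponent. In Theorem \ref{thm:flex} we show that this class is flexible up to a sharp regularity threshold for the velocity.

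\section{Statement and discussion of the main results}

For smooth solutions of Maxwell's equations with $\div E=\div B=0$, the Lorentz force has the conservative form
\begin{equation}\label{Poynting}
j\times B=-\tfrac1c\partial_t(E\times B)+\div(E\otimes E+B\otimes B)-\tfrac12\nabla\big(|E|^2+|B|^2\big).
\end{equation}
The right-hand side makes sense for fields of finite energy. It is the limit of the products $j_\varepsilon\times B_\varepsilon$ of the fields mollified in space, and it is the usual product when $j\in L^2_{t,x}$.

\begin{definition}\label{def:weak}
A \emph{weak solution} is a triple $(u,E,B)\in C_b(\R^+;L^2)$ of divergence-free fields, with $\nabla u\in L^2(\R^+;L^2)$, that solves \eqref{NSM} in the sense of distributions, the Lorentz force being given by \eqref{Poynting}.
\end{definition}

Ohm's law is meaningful here, since $u\times B\in L^2_tL^{3/2}$.

\begin{theorem}\label{thm:existence}
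Let $\nu,\sigma,c>0$, and let $u_0,E_0,B_0\in L^2(\R^3)$ be divergence-free. There are infinitely many weak solutions with these initial data such that
\begin{equation}\label{reg}
u\in C\big((0,\infty);H^s\big)\ \text{ for all }s<\tfrac32,\qquad
j\in L^2(\R^+;L^2+L^q)\ \text{ for all }q\in[\tfrac32,2).
\end{equation}
Given $\varepsilon>0$ and $q_0\in[\frac32,2)$, they can be chosen so that $j=j^\flat+j^\sharp$, where $\norm{j^\sharp}_{L^2(\R^+;L^2+L^{q_0})}\le\varepsilon$ and, for all $t\ge0$,
\begin{equation}\label{energy:eps}
\frac12\norm{(u,E,B)(t)}_{L^2}^2+\int_0^t\Big(\nu\norm{\nabla u}_{L^2}^2+\frac1\sigma\norm{j^\flat}_{L^2}^2\Big)\le\frac12\norm{(u_0,E_0,B_0)}_{L^2}^2+\varepsilon .
\end{equation}
\end{theorem}

\begin{remark}
These are not Leray solutions. We do not obtain $j\in L^2_{t,x}$, and the Lorentz force is only a distribution. The existence of solutions satisfying \eqref{energy} itself, for arbitrary data in $\R^3$, is not settled here.
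\end{remark}

The second result shows how little the equations constrain the velocity in this class.

\begin{theorem}\label{thm:flex}
Let $v\in C_c^\infty([0,\infty)\times\R^3)$ and $E_0,B_0\in L^2(\R^3)$ be divergence-free. For every $s<\frac32$ and $\varepsilon>0$, there is a weak solution with data $(v(0),E_0,B_0)$ that satisfies \eqref{reg} and
\[
\norm{u-v}_{L^\infty(\R^+;H^s)}+\norm{u-v}_{L^2(\R^+;H^s)}\le\varepsilon .
\]
In particular, there are nonzero weak solutions with zero initial data.
\end{theorem}

\begin{remark}
The exponent $\frac32$ is sharp. If $u\in L^2_tH^s$ with $s>\frac32$, then $u\in L^2_tL^\infty$. For zero data, estimate \eqref{growth} below gives $E=B=0$. The velocity is then a solution of the Navier--Stokes equations in the Serrin class, so it vanishes.
\end{remark}

\begin{remark}
The Navier--Stokes solutions built in \cite{BV19,CL22} are less regular than Leray solutions. Here the velocity lies in Leray's class, and it can be arbitrarily small in the Fujita--Kato space $C_t\dot H^{1/2}$. The regularity of the electromagnetic field is therefore essential to the uniqueness statements of \cite{GIM14,HIS26}.
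\end{remark}

\medskip
\noindent\textbf{Strategy of proof and limitations.}
Take $c=\sigma=1$. The energy of a high-frequency wave moving in the direction $\omega$ grows at the rate $u\cdot\omega-1$. A velocity of unit size, supported in a ball of radius $\rho$ that travels with the wave, has $H^s$ norm of order $\rho^{3/2-s}$. One can thus prescribe the energy $a(t)$ of a thin beam at almost no cost in the velocity. The beam exerts on the fluid the force $-\dot a\,\omega$, concentrated on its ray, and sums of such forces approximate any force modulo gradients. We use them to cancel the error in the momentum equation. Maxwell's equations and Ohm's law are solved exactly at every step.

The main difficulty is to produce the beams without changing the data. In Section \ref{sec:amplifier}, a small oscillating velocity scatters the existing magnetic field into a seed, which is then amplified. Section \ref{sec:beams} turns the result into a beam of prescribed energy. This requires a nonzero field to scatter. Where there is none, we create it in Section \ref{sec:vacuum} by an infinite chain of amplifications that accumulate at $t=0$. The chain is in the spirit of the counterexamples to unique continuation in \cite{P61,AB95}. The iteration is carried out in Section \ref{sec:proofs}.

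The current of a beam is small in $L^q$ for $q<2$ because the beam is thin, but it is not small in $L^2$. This is why the endpoint is lost. We treat only the solenoidal law, since otherwise \eqref{Poynting} contains the term $E\div E$, which is not defined for $E\in L^2$. We claim no uniformity in $c$.

\section{Preliminaries}

\subsection{Notation}
Measuring $t$, $x$, the fields $(u,E,B)$ and $j$ in units of $(\sigma c^2)^{-1}$, $(\sigma c)^{-1}$, $c$ and $\sigma c^2$ reduces \eqref{NSM} to the case $c=\sigma=1$, which we assume from now on. We write $F=(E,B)$ and denote the $L^2(\R^3)$ norm by $\norm\cdot$. All velocities and electromagnetic fields are divergence-free. The letters $c,C$ now denote positive constants, and $\mathcal M$ is the space of finite vector measures on $\R^3$.

A \emph{ray} of direction $\omega\in\mathbb S^2$ is a curve $\gamma(t)=y+t\omega$. We write $\delta_\gamma$ for the Dirac mass at $\gamma(t)$, and $\partial_\omega=\omega\cdot\nabla$.

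We fix a smooth radial function $\chi$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, with $-2\le x\cdot\nabla\chi\le0$. Set
\[
W_\omega\bydef\tfrac12\nabla\times(\chi\,\omega\times x).
\]
This field equals $\omega$ on the unit ball. Its radial and tangential parts are those of $\omega$ multiplied by $\chi$ and by $\chi+\frac12x\cdot\nabla\chi$. Hence $|W_\omega|\le1$.

\subsection{Maxwell's equations with a given velocity}
For $u\in L^1_{\rm loc}L^\infty$ and a source $h\in L^1_{\rm loc}L^2$, the system
\begin{equation}\label{MO}
\partial_tE-\nabla\times B=-E-\PP(u\times B+h),\qquad\partial_tB+\nabla\times E=0
\end{equation}
is well posed in $L^2$. We take $h=0$ unless a source is mentioned. The identity
\[
\frac12\frac{d}{dt}\norm F^2+\norm E^2=\int u\cdot(E\times B)-\int h\cdot E
\]
and the bound $|E\times B|\le\frac12|F|^2$ give, for $t_0\le t$,
\begin{equation}\label{growth}
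\norm{F(t)}\le e^{\frac12\int_{t_0}^t\norm u_{L^\infty}}\Big(\norm{F(t_0)}+\int_{t_0}^t\norm h\Big).
\end{equation}
When $h=0$, the same identity gives
\begin{equation}\label{growth2}
\norm{F(t)}\ge e^{-\int_{t_0}^t(1+\norm u_{L^\infty})}\norm{F(t_0)},\qquad
\norm{F(t)}^2+\int_{t_0}^t\norm E^2\le e^{\int_{t_0}^t\norm u_{L^\infty}^2}\norm{F(t_0)}^2,
\end{equation}
and $B$ solves
\begin{equation}\label{wave}
\partial_t^2B-\Delta B+\partial_tB+u\cdot\nabla B-B\cdot\nabla u=0 .
\end{equation}
For velocities that are smooth in $x$, the pair $(B,\partial_tB)$ therefore propagates with speed at most one.

The operator $\mathcal C\bydef|D|^{-1}\nabla\times$ is a real isometric involution on divergence-free fields. The complex field $Z\bydef B-i\mathcal CE$ has the same norm as $F$, and \eqref{MO} becomes
\begin{equation}\label{half}
(\partial_t+i|D|)Z=i\mathcal C(E+u\times B+h)=\mathcal L_+Z+\mathcal L_-\bar Z+i\mathcal Ch,
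\end{equation}
where $\mathcal L_\pm Y\bydef\mp\frac12Y+\frac i2\mathcal C(u\times Y)$.

The next lemma says that a source moving along a ray hardly radiates in other directions. It is a standard local smoothing estimate (compare \cite{KPV91}), proved in Appendix \ref{app}.

\begin{lemma}\label{lem:Kato}
Let $h(t,x)$ be supported within distance $\rho$ of a ray of direction $\omega$. If $\Sigma\subset\{\xi:|\xi/|\xi|-\omega|\ge\alpha\}$ is measurable, then
\[
\Big\|\int e^{it|D|}1_\Sigma(D)h(t)\,dt\Big\|\le C(\rho/\alpha)^{1/2}\norm h_{L^2L^2}.
\]
\end{lemma}

\subsection{Functional framework}
Forces are tested against divergence-free fields in $C_c^\infty((0,\infty)\times\R^3)$, so gradients are ignored. Let $\X$ be the space of forces of the form
\[
\partial_t\m+\div\RR,\qquad(\m,\RR)\in C_b(\R^+;L^1),\quad\RR=\RR^T,\quad(\m,\RR)(0)=0 .
\]
It is a Banach space for the norm given by the infimum of $\norm{(\m,\RR)}_{L^\infty L^1}$ over all representations.

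\begin{lemma}\label{lem:X}
\begin{enumerate}
\item For $h\in L^2(\R^+;\mathcal M)$ and $\lambda>0$, one has $\norm{\Delta e^{\lambda\Delta}h}_\X\le C\lambda^{-3/4}\norm h_{L^2\mathcal M}$.
\item If $h$ vanishes for $t>T$, then $\norm h_\X\le C_T\norm h_{L^2\mathcal M}$. A sequence of such forces that is bounded in $L^2\mathcal M$, tight, and convergent in the sense of distributions converges in $\X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $h$ by zero to $t<0$. Modulo gradients, $f=\Delta e^{\lambda\Delta}h$ is the divergence of $\RR_0=(\nabla+\nabla^T)e^{\lambda\Delta}h$. The norms of $f$ and $\RR_0$ in $L^2L^1$ are at most $C\lambda^{-1}\norm h_{L^2\mathcal M}$ and $C\lambda^{-1/2}\norm h_{L^2\mathcal M}$. For $\tau>0$, the force $f$ is represented by
\[
\m(t)=\int_{t-\tau}^t\Big(1-\frac{t-t'}\tau\Big)f(t')\,dt',\qquad\RR(t)=\frac1\tau\int_{t-\tau}^t\RR_0(t')\,dt'.
\]
The choice $\tau=\lambda^{1/2}$ proves (1). For (2), write
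\[
h=\partial_t\int_0^te^{\lambda_0\Delta}h\,dt'-\int_0^{\lambda_0}\Delta e^{\lambda\Delta}h\,d\lambda .
\]
The last term has norm at most $C\lambda_0^{1/4}\norm h_{L^2\mathcal M}$, and $\lambda_0=1$ gives the bound. If $h_n$ is bounded, tight and tends to zero in the sense of distributions, then $\int_0^te^{\lambda_0\Delta}h_n$ tends to zero in $L^1$ for each $t$. It does so uniformly in $t$, by equicontinuity. We let $n\to\infty$ and then $\lambda_0\to0$.
\end{proof}

\subsection{States}
A \emph{state} is a pair $(u,F)\in C_b(\R^+;L^2)$ that solves \eqref{MO} for $t>0$ and satisfies
\[
\nabla u\in L^2(\R^+;L^2),\qquad u\in L^2(1,\infty;L^\infty),\qquad u\in C^1((0,\infty);H^m)\ \text{ for all }m.
\]
Its current is $j=E+\PP(u\times B)$, and its \emph{residual} is the force
\[
\Res\bydef\partial_tu+\div(u\otimes u)-\nu\Delta u-j\times B .
\]
For $t_0>0$, consider any solution of \eqref{MO} that has the velocity of a state and starts at a time $t_1\ge t_0$. By \eqref{growth2}, it is bounded in $L^\infty L^2$, and its current in $L^2L^2$, by $C(t_0)$ times its initial norm.

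For two states with the same initial data, we set
\[
d_{s,q}\bydef\norm{u'-u}_{L^\infty H^s\cap L^2H^s}+\norm{j'-j}_{L^2(L^2+L^q)},\qquad1\le s<\tfrac32,\quad\tfrac32\le q<2 .
\]
If $u'-u\in C_b(\R^+;H^1)$ is supported in a ball, then \eqref{Poynting} gives
\begin{equation}\label{res:cont}
\norm{\Res'-\Res}_\X\le C\big(\norm{u'-u}_{L^\infty H^1}+\norm{F'-F}_{L^\infty L^2}\big),
\end{equation}
where $C$ depends on $\nu$, the radius of the ball and the two energies.

Let $w\in C^1_tH^m$, for all $m$, have compact support in $(0,\infty)\times\R^3$. The \emph{modification} of $(u,F)$ by $w$ is the state $(u+w,F')$ such that $F'=F$ near $t=0$. Suppose that fields $w_n$ have supports in a fixed compact set, are uniformly bounded, and tend to zero in $L^\infty H^s$. Then $w_n\times B\to0$ in $L^2L^2$. By \eqref{growth}, \eqref{growth2} and \eqref{res:cont}, the corresponding modifications satisfy
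\begin{equation}\label{small}
d_{s,q}+\norm{F'-F}_{L^\infty L^2}+\norm{\Res'-\Res}_\X\to0 .
\end{equation}

A state is \emph{non-degenerate} if $B$ does not vanish identically on any cylinder $(0,\tau)\times D$, where $D$ is a ball. Modifications preserve this property.

\section{Amplification along a ray}\label{sec:amplifier}

From now on, $N$ is a large parameter and $\rho\bydef N^{-1/10}$.

\begin{lemma}\label{lem:amp}
Fix $A\ge1$ and constants $K_m$, $m\ge0$, and let $N$ be large in terms of these. Let $\omega\in\mathbb S^2$ and $I=[t_*,t^*]$. Let $u\in C^1(I;H^m)$ for all $m$, with
\begin{equation}\label{H1}
|I|\ge\frac1{\log N},\qquad\int_I(1+\norm u_{L^\infty})\le\frac14,\qquad\norm{u(t)}_{C^m}\le K_m(\log N)^{m+1}.
\end{equation}
Let $\norm{F_*}\le2$. Suppose that there are orthogonal unit vectors $\p,\n$ and a real smooth function $\theta$, supported in a ball of radius $2$, such that
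\begin{equation}\label{H2}
\Big|\int(\p\cdot B_*)\,\n\cdot\nabla\theta\Big|\ge N^{-20},\qquad\norm{\partial_\omega^m\nabla^l\theta}_{L^\infty}\le K_{m+l}N^{m+2l}.
\end{equation}
Then there are a point $y$ within distance $2\rho$ of $\supp B_*\cap\supp\theta$, and a velocity $w=w^1+w^2$, with the following properties.
\begin{enumerate}
\item The fields $w^1,w^2$ belong to $C^1(I;H^m)$ for all $m$, vanish near the endpoints of $I$, and are supported in the tube $|x-y-(t-t_*)\omega|\le4\rho$. The field $w^2$ vanishes for $t\ge t_*+1/N$, and
\[
\norm{\nabla^mw^1}_{L^\infty}\le C_m\rho^{-m}(\log N)^{m+2},\quad\norm{w^2}_{C^2}\le\frac CN,\quad\norm{\partial_\omega^mw^2}_{L^\infty}\le C_mN^m.
\]
\item One has $\int_I\norm{u+w}_{L^\infty}\le2A\log N+C$. Hence the flow of \eqref{MO} with velocity $u+w$ has norm at most $CN^A$ on $I$.
\item The solution with velocity $u+w$ and datum $F(t_*)=F_*$ satisfies $\norm{F(t^*)}\ge N^{A-61}$.
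\end{enumerate}
\end{lemma}

By (1) and interpolation, for $0\le s<\frac32$,
\begin{equation}\label{w:small}
\norm w_{L^\infty_{t,x}}\le C(\log N)^2,\qquad\norm w_{L^\infty H^s}\le C\rho^{3/2-s}(\log N)^4 .
\end{equation}

\begin{proof}
Set $\tau=N^{-30}$ and $I'=[t_*+\tau,t^*-\tau]$. Write $z=x-y-(t-t_*)\omega$, where $y$ will be chosen in Step 3.

\emph{Step 1: the amplifier.} Choose a smooth function $g\ge0$, supported in the middle third of $I$, with $\int g=2A\log N$ and $|g^{(m)}|\le C_m(\log N)^{m+2}$. Put $\Lambda(t)=\exp(\frac12\int_{t_*}^tg)$. The field
\[
\mathbf a\bydef\Big(\int_0^1\lambda\,u(t,x-z+\lambda z)\,d\lambda\Big)\times z
\]
satisfies $\nabla\times\mathbf a=u$ and $|\mathbf a|\le|z|\norm u_{L^\infty}$. Let $0\le\vartheta_1\le1$ be a smooth cutoff in time, equal to $1$ on $I'$ and vanishing near the endpoints of $I$. Define
\[
w^1\bydef\vartheta_1(t)\,\nabla\times\Big(\chi\Big(\frac z{2\rho}\Big)\big(\tfrac12g\,\omega\times z-\mathbf a\big)\Big).
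\]
This field obeys the bounds in (1). Since $|W_\omega|\le1$, we have
\begin{equation}\label{sheath}
|u+w^1|\le g+C\norm u_{L^\infty},\qquad u+w^1=g\omega\quad\text{if }t\in I',\ |z|\le2\rho .
\end{equation}

\emph{Step 2: an adjoint wave.} We use the expansion of geometric optics \cite{Lax57}. Let $\mathcal D=-\partial_t^2+\Delta+\partial_t+g\partial_\omega$. In the variables $(t,z)$,
\[
\mathcal D(e^{iN\omega\cdot z}b)=e^{iN\omega\cdot z}\big(iN(2\partial_t+g-1)b+\mathcal D'b\big),
\]
where $\mathcal D'=\Delta-(\partial_t-\partial_\omega)^2+\partial_t+(g-1)\partial_\omega$. Define $b_0=\Lambda^{-1}e^{(t-t_*)/2}\chi(z/\rho)$, and then $b_{m+1}$ by
\[
i(2\partial_t+g-1)b_{m+1}=-\mathcal D'b_m,\qquad b_{m+1}(t_*)=0 .
\]
Each $b_m$ is supported in $|z|\le2\rho$. By induction, $|\partial_{t,z}^\beta b_m|\le C\Lambda(t)^{-1}\rho^{-2m-|\beta|}$. The function
\[
\Psi\bydef\operatorname{Re}\Big(e^{iN\omega\cdot z}\sum_{m\le100}N^{-m}b_m\Big)
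\]
therefore satisfies
\begin{equation}\label{WKB}
\norm{\mathcal D\Psi(t)}\le N^{-70}\Lambda(t)^{-1},\qquad|\partial_{t,x}^\beta\Psi|\le CN^{|\beta|}\Lambda(t)^{-1}.
\end{equation}
At time $t_*$ it equals $\Psi_0(x-y)$, where $\Psi_0(x)=\chi(x/\rho)\cos(N\omega\cdot x)$.

\emph{Step 3: the seed.} By Poincar\'e's inequality, the matrix $\Gamma=\int\nabla\Psi_0\otimes\nabla\Psi_0$ satisfies $\Gamma\ge c\rho\id$. Let $\mathbf k=\Gamma^{-1}(\p\times\n)$, so that $|\mathbf k|\le N$, and set
\[
V_y\bydef\p\times\nabla\big(\theta(x)\,\mathbf k\cdot\nabla\Psi_0(x-y)\big).
\]
This field is divergence-free and orthogonal to $\p$. For every $x$,
\[
\int V_y(x)\cdot\nabla\Psi_0(x-y)\,dy=(\p\times\nabla\theta)\cdot\Gamma\mathbf k=\n\cdot\nabla\theta .
\]
Indeed, the term in which $\theta$ is not differentiated pairs a divergence-free field with a gradient, so it integrates to zero. Only those $y$ in a ball of radius $3$ contribute. By \eqref{H2}, we can thus choose $y$ so that
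\[
J\bydef\int(\p\cdot B_*)\,V_y\cdot\nabla\Psi_0(x-y)\,dx\qquad\text{satisfies}\qquad|J|\ge cN^{-20}.
\]
Since $J\ne0$, the point $y$ is located as stated. Let $\vartheta_2\in C_c^\infty(1,2)$ have integral $1$, and define
\[
w^2\bydef\pm N^{-9}\vartheta_2\Big(\frac{t-t_*}\tau\Big)V_y .
\]
As $|\partial_\omega^m\nabla^lV_y|\le CN^{4+m+2l}$, property (1) holds. Property (2) follows from \eqref{sheath} and \eqref{growth}, which also give $\norm{F(t)}\le C\Lambda(t)$.

\emph{Step 4: the lower bound.} Write $B_\p=\p\cdot B$ and
\[
\ell(t)\bydef\int\big(\Psi\,\partial_tB_\p-B_\p\,\partial_t\Psi+B_\p\Psi\big),\qquad\text{so that}\qquad|\ell(t)|\le CN\Lambda(t)^{-1}\norm{F(t)} .
\]
For $t\in I'$, the velocity on the support of $\Psi$ is $g\omega+w^2$, and its $\p$-component is constant in $x$. Hence \eqref{wave} gives
\[
\dot\ell=\int B_\p\,\mathcal D\Psi+\int B_\p\,w^2\cdot\nabla\Psi .
\]
The first term is $O(N^{-70})$ by \eqref{WKB}. For $t\le t_*+2\tau$, Faraday's equation gives $\norm{B(t)-B_*}_{H^{-1}}\le C\tau$. The function $V_y\cdot\nabla\Psi$ is $O(N^7)$ in $H^1$, and its time derivative is $O(N^6)$ in $L^2$. It follows that
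\[
\ell(t^*-\tau)=\ell(t_*+\tau)\pm N^{-9}\tau\big(J+O(N^7\tau)\big)+O(N^{-70}).
\]
The number $\ell(t_*+\tau)$ does not depend on the sign. For one of the two signs, we thus have $|\ell(t^*-\tau)|\ge cN^{-59}$, whence $\norm{F(t^*-\tau)}\ge cN^{A-60}$. Since $g=0$ after that time, \eqref{growth2} gives (3).
\end{proof}

\section{Beams of prescribed energy}\label{sec:beams}

Lemma \ref{lem:amp} does not describe the wave that has been amplified. The next lemma shows that it can only be a beam. It is a special case of the propagation of microlocal defect measures \cite{G91,T90}, with a singular source.

\begin{lemma}\label{lem:transport}
Let $u\in C^1([t_*,T];H^m)$ for all $m$, and let $\gamma_N\to\gamma$ be rays of direction $\omega$. Let $G_N=(E_N,B_N)$ be bounded in $L^\infty L^2$ and solve \eqref{MO} with $G_N(t_*)=0$ and sources $h_N$. Suppose that $h_N$ is supported within distance $4\rho$ of $\gamma_N$ and that $\norm{h_N}_{L^\infty L^2}\le(\log N)^3$. Then, uniformly in $t$ as $N\to\infty$,
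\begin{equation}\label{polar}
\norm{E_N+\omega\times B_N}+\norm{\omega\cdot B_N}\to0,\qquad\int_{|x-\gamma(t)|\ge r}|G_N|^2\to0\quad\text{for all }r>0 .
\end{equation}
At times when $h_N=0$, the energy $\mathcal E_N=\frac12\norm{G_N}^2$ satisfies
\begin{equation}\label{ODE}
\dot{\mathcal E}_N=\big(\omega\cdot u(t,\gamma(t))-1\big)\mathcal E_N+o(1).
\end{equation}
\end{lemma}

\begin{proof}
All limits below are uniform in $t$. H\"older's inequality gives $\norm{h_N}_{L^{6/5}}\le C\rho(\log N)^3$, so $h_N\to0$ in $H^{-1}$. Let $Z_N=B_N-i\mathcal CE_N$. The operators $\mathcal L_\pm$ are bounded on $H^{-1}$, so \eqref{half} gives $Z_N\to0$ in $H^{-1}$.

\emph{Direction.} Set $Y_N=(2i)^{-1}\langle D\rangle^{-1}\mathcal L_-\bar Z_N$, which tends to zero in $L^2$. We have $\partial_t\bar Z_N=i|D|\bar Z_N+o(1)$ in $H^{-1}$. Both $\partial_t\mathcal L_-$ and $[\mathcal L_-,|D|]$ are bounded on $H^{-1}$. Therefore, in $L^2$,
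\[
(\partial_t+i|D|)Y_N=\langle D\rangle^{-1}|D|\mathcal L_-\bar Z_N+o(1)=\mathcal L_-\bar Z_N+o(1).
\]
Let $Q$ be a smooth scalar Fourier multiplier of order zero that vanishes in a conic neighborhood of $\omega$. The commutator $[Q,\mathcal L_+]$ maps $H^{-1}$ to $L^2$. Hence $X_N=Q(Z_N-Y_N)$ solves
\[
(\partial_t+i|D|)X_N=\mathcal L_+X_N+iQ\mathcal Ch_N+o(1).
\]
By Lemma \ref{lem:Kato}, the Duhamel integral of $Q\mathcal Ch_N$ is $O(\rho^{1/2}(\log N)^3)$. Gr\"onwall's lemma gives $QZ_N\to0$ in $L^2$. Since $Q$ is arbitrary and the low frequencies of $Z_N$ tend to zero, both $\mathcal CZ_N-i\omega\times Z_N$ and $\omega\cdot Z_N$ tend to zero in $L^2$. As $B_N=\operatorname{Re}Z_N$ and $E_N=-\operatorname{Im}\mathcal CZ_N$, the first limit in \eqref{polar} follows. With $\mathsf e_N=\frac12|G_N|^2$, it implies that, up to errors tending to zero in $L^1$,
\begin{equation}\label{moments}
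|E_N|^2\simeq\mathsf e_N,\qquad E_N\times B_N\simeq\mathsf e_N\omega,\qquad\mathsf e_N\id-E_N\otimes E_N-B_N\otimes B_N\simeq\mathsf e_N\,\omega\otimes\omega .
\end{equation}

\emph{Position.} Let $\varphi=\varphi_0(x-t\omega)$, where $\varphi_0$ is smooth and constant outside a ball. The local energy identity reads
\[
\frac d{dt}\int\varphi\,\mathsf e_N=\int\nabla\varphi\cdot(E_N\times B_N-\mathsf e_N\omega)-\int\varphi|E_N|^2-\int\PP(\varphi E_N)\cdot(u\times B_N+h_N).
\]
The field $\varphi E_N-\PP(\varphi E_N)=\nabla\Delta^{-1}(\nabla\varphi\cdot E_N)$ is bounded in $L^6$. It tends to zero in $L^2$, because $\nabla\varphi\cdot E_N$ has bounded support and tends to zero in $H^{-1}$. Using \eqref{moments}, we obtain
\[
\frac d{dt}\int\varphi\,\mathsf e_N=\int\varphi\,(u\cdot\omega-1)\,\mathsf e_N-\int\varphi\,E_N\cdot h_N+o(1).
\]
If $\varphi\ge0$ vanishes near $\gamma$, the term in $h_N$ is zero for large $N$. Gr\"onwall's lemma then gives the second limit in \eqref{polar}. The choice $\varphi=1$ gives \eqref{ODE}.
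\end{proof}

\begin{proposition}\label{prop:beam}
Let $(u,F)$ be a non-degenerate state and $\gamma$ a ray of direction $\omega$. Let $a\in C_c^\infty(0,\infty)$ be nonnegative, and let $H\in C_b(\R^+;L^2)$. For all $s,q$ and $\eta>0$, there is a modification $(u',F')$ such that
\begin{gather*}
d_{s,q}\le\eta,\qquad\norm{\Res'-\Res-\dot a\,\omega\,\delta_\gamma}_\X\le\eta,\\
\norm{(H+F'-F)(t)}^2\le\norm{H(t)}^2+2a(t)+\eta\qquad\text{for all }t\ge0 .
\end{gather*}
\end{proposition}

\begin{proof}
Choose a small ball $D$ centered at $\gamma(0)$, and a small $\tau>0$ with $\supp a\subset(\tau,\infty)$. By Lemma \ref{lem:X}, we may replace $\gamma$ by any parallel ray that meets $[0,\tau]\times\bar D$.

\emph{Step 1: a non-constant field.} We may assume that $B(t_*)$ is not constant in $D$ for some $t_*\in(0,\tau)$. Suppose, indeed, that $B=\beta(t)$ on $(0,\tau)\times D$. By non-degeneracy, $\beta\ne0$ on some interval $I_0$, which we take shorter than a quarter of the radius of $D$. Modify the state by a small smooth $w\ne0$ supported in $I_0\times\frac12D$; this is harmless by \eqref{small}. By finite speed of propagation, the new field equals $\beta$ near $\partial D$ for $t\in I_0$. If it were constant in $x$, it would equal $\beta$ on $I_0\times D$. Then \eqref{wave} would give $\beta\cdot\nabla w=0$, which is impossible.

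If $\n\cdot\nabla(\p\cdot B(t_*))$ vanished in $D$ for all $\p\perp\n$, then $\nabla B(t_*)$ would be a multiple of the identity, hence zero. So there are orthogonal unit vectors $\p,\n$ and $\theta\in C_c^\infty(D)$ with $\int(\p\cdot B(t_*))\,\n\cdot\nabla\theta\ne0$.

Fix a short interval $I=[t_*,t^*]\subset(0,\tau)$, a time $T$ beyond the support of $a$, and a cutoff $\zeta\in C_c^\infty(t^*,T)$ equal to $1$ near $\supp a$. The constants $c,C$ below may depend on these choices. They do not depend on the parameters $\kappa$, $r$, $N$, which will be chosen in this order.

\emph{Step 2: a weak beam.} For large $N$, Lemma \ref{lem:amp} applies on $I$, with $A=62$, to a fixed multiple of $F(t_*)$. The modified field has norm at least $cN$ at time $t^*$. Given $\kappa\in(0,1)$, let $t_N\in I$ be the first time at which its distance to $F$ equals $\kappa$. Multiply $w$ by a cutoff equal to $1$ before $t_N$ and to $0$ after $t_N+1/N$, and call the result $w_N$. Let $G_N$ be the resulting increment of $F$ on $I$.

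By \eqref{w:small}, $\norm{G_N}=\kappa+o(1)$ during the cutoff. Afterwards $G_N$ solves \eqref{MO} with velocity $u$. So \eqref{growth2} gives
\[
\sup_I\norm{G_N}\le C\kappa,\qquad\norm{G_N(t^*)}\ge c\kappa .
\]
Along a subsequence, $\frac12\norm{G_N(t^*)}^2$ converges, and so do the axes of the tubes. We take their limit as the ray $\gamma$. Let $\mathcal E^\circ>0$ solve
\[
\dot{\mathcal E}^\circ=\big(\omega\cdot u(t,\gamma(t))-1\big)\mathcal E^\circ,\qquad\mathcal E^\circ(t^*)=\lim\tfrac12\norm{G_N(t^*)}^2 .
\]
Then $\mathcal E^\circ+|\dot{\mathcal E}^\circ|\le C\kappa^2$ on $[t^*,T]$.

\emph{Step 3: modulation.} Let $(\bar u,\bar F)$ be the modification of $(u,F)$ by
\[
\bar w\bydef W_\omega\Big(\frac{x-\gamma(t)}r\Big)\,\frac d{dt}\log\Big(1+\frac a{\mathcal E^\circ}\Big).
\]
As $r\to0$, this field stays bounded and tends to zero in $L^\infty H^s$. We fix $r$ so that the left-hand side of \eqref{small} is at most $\kappa$.

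Let $(u',F')$ be the modification of $(\bar u,\bar F)$ by $w_N$, and set $G_N=F'-\bar F=(E_N,B_N)$. This agrees with Step 2 on $I$, where $\bar w=0$. The field $G_N$ solves \eqref{MO} with velocity $\bar u$ and source $w_N\times B'$. Lemma \ref{lem:transport} applies on $[t_*,T]$. Since
\[
\omega\cdot\bar u(t,\gamma(t))-1=\frac d{dt}\log(\mathcal E^\circ+a),
\]
it shows that $\frac12\norm{G_N}^2\to\mathcal E^\circ+a$ uniformly on $[t^*,T]$. After time $T$, the velocity is $u$ again. For large $N$, we therefore have
\begin{equation}\label{GN}
\norm{G_N(t)}^2\le2a(t)+C\kappa^2\quad\text{for all }t,\qquad\norm{j'-\bar j}_{L^2(T,\infty;L^2)}\le C\kappa .
\end{equation}

\emph{Step 4: the estimates.} By \eqref{polar}, the field $G_N$ concentrates at $\gamma(t)$. Its scalar product with a fixed element of $C([t_*,T];L^2)$ thus tends to zero uniformly. With \eqref{GN}, this gives
\[
\norm{H+F'-F}^2\le\norm H^2+2a+C\kappa\qquad\text{for large }N.
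\]
Concentration also implies that $G_N\to0$ in $L^\infty(t_*,T;L^2+L^q)$, while
\[
\norm{w_N\times B'}_{L^q}\le C(\log N)^2\rho^{3/q-3/2}\to0 .
\]
As $j'-\bar j=E_N+\PP(\bar u\times B_N+w_N\times B')$, we deduce from \eqref{w:small} and \eqref{GN} that $d_{s,q}\le C\kappa$.

It remains to compute the residual. The part of $\Res'-\bar\Res$ that involves $w_N$ tends to zero in $\X$, as in \eqref{res:cont}. The other part is
\[
f_N\bydef\bar j\times\bar B-j'\times B'=\partial_t\m_N+\div\RR_N ,
\]
where $\m_N$ and $\RR_N$ are the increments of $E\times B$ and of $\frac12|F|^2\id-E\otimes E-B\otimes B$. By \eqref{polar} and \eqref{moments}, we have on $(t^*,T)$
\[
\m_N\rightharpoonup(\mathcal E^\circ+a)\,\omega\,\delta_\gamma,\qquad\RR_N\rightharpoonup(\mathcal E^\circ+a)\,\omega\otimes\omega\,\delta_\gamma,\qquad f_N\rightharpoonup(\dot{\mathcal E}^\circ+\dot a)\,\omega\,\delta_\gamma .
\]
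On that interval, the currents are bounded in $L^\infty L^2$ and the magnetic fields are tight in $L^2$. So $\zeta f_N$ is bounded in $L^2L^1$ and tight. By Lemma \ref{lem:X}, it converges in $\X$ to $(\zeta\dot{\mathcal E}^\circ+\dot a)\,\omega\,\delta_\gamma$, which is within $C\kappa^2$ of $\dot a\,\omega\,\delta_\gamma$. Finally,
\[
(1-\zeta)f_N=\partial_t\big((1-\zeta)\m_N\big)+\div\big((1-\zeta)\RR_N\big)+\dot\zeta\,\m_N .
\]
On the support of $1-\zeta$ we have $a=0$, so $\norm{(\m_N,\RR_N)}_{L^1}\le C\kappa$ by \eqref{GN}. This force thus has norm at most $C\kappa$ in $\X$. Taking $\kappa$ small completes the proof.
\end{proof}

\section{Creation of a field from the vacuum}\label{sec:vacuum}

We now show that non-degeneracy can always be arranged. We consider states whose velocity $v$ satisfies
\begin{equation}\label{tame}
\norm{v(t)}_{C^m}\le C_mt^{-3/4-m/2}\qquad\text{for }0<t\le1\text{ and all }m.
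\end{equation}

\begin{lemma}\label{lem:chain}
Let $v$ be the velocity of a state, and assume \eqref{tame}. Let $x_*\in\R^3$, $\eta>0$ and $s<\frac32$. There are a time $t_0\le\eta$, a velocity $w$, and a field $G=(E,B)\in C([0,t_0];L^2)$ such that:
\begin{enumerate}
\item $w\in C^1((0,t_0];H^m)$ for all $m$, it vanishes near $t_0$, and it is supported in $|x-x_*|\le2t$;
\item $\norm w_{L^\infty H^s}\le\eta$, and $w(t)\to0$ in $H^{s'}$ as $t\to0$, for all $s'<\frac32$;
\item $G$ solves \eqref{MO} for $t>0$ with velocity $v+w$, and its current is bounded in $L^2$;
\item $G(0)=0$, while $B$ is supported in $|x-x_*|\le t$ and is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $A=10^4$, $t_k=1/k$ and $N_k=\exp((100/99)^k)$, so that $N_{k-1}=N_k^{0.99}$. Let $\omega_k=e_1$ for odd $k$ and $\omega_k=e_2$ for even $k$. Put
\[
\mathcal Z_k\bydef\{\xi:|\xi|\le N_k^2,\ |\omega_k\cdot\xi|\le N_k\}.
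\]
Call a nonzero field $G$ \emph{$k$-localized} if $B$ and $\nabla\times E$ are supported in $|x-x_*|\le t_k$ and
\[
\norm{1_{\mathcal Z_k^c}(D)G}\le N_k^{-A}\norm G .
\]
We claim that the following holds for all large $k$. If $G(t_k)$ is $k$-localized, then there is a velocity $w$ on $[t_k,t_{k-1}]$, given by Lemma \ref{lem:amp} with $N=N_k$ and $\omega=\omega_k$, for which $G(t_{k-1})$ is $(k-1)$-localized and
\begin{equation}\label{chain:growth}
\norm{G(t_{k-1})}\ge N_k^{A-61}\norm{G(t_k)},\qquad\sup_{[t_k,t_{k-1}]}\norm G\le CN_k^A\norm{G(t_k)} .
\end{equation}
To prove the claim, write $N=N_k$ and $\omega=\omega_k$, and normalize $\norm{G(t_k)}=1$.

\emph{Step 1: amplification.} Because of the supports, $\hat B$ and $\partial_t\hat B$ are bounded for $|\xi|\le1$. As $|\hat E|=|\partial_t\hat B|/|\xi|$, the frequencies $|\xi|\le c$ carry at most a quarter of the energy, for some fixed $c>0$. The volume of $\mathcal Z_k$ is at most $CN^5$. Hence there is $\xi_0\in\mathcal Z_k$, with $|\xi_0|\ge c$, such that
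\[
|\hat B(t_k,\xi_0)|+|\partial_t\hat B(t_k,\xi_0)|\ge N^{-3}.
\]
Let $G$ evolve with velocity $v$. By \eqref{wave} and the bound on the support, $|\partial_t^2\hat B(t,\xi_0)|\le N^5$. Taylor's formula then gives $|\hat B(t_*,\xi_0)|\ge N^{-13}$ for $t_*=t_k$ or for $t_*=t_k+N^{-9}$.

Since $\hat B\perp\xi_0$, condition \eqref{H2} holds with $\n=\xi_0/|\xi_0|$, a suitable $\p\perp\n$, and $\theta$ equal to $\chi(x-x_*)$ times the sine or the cosine of $\xi_0\cdot x$. Condition \eqref{H1} holds on $[t_*,t_{k-1}]$ by \eqref{tame}. The constants $K_m$ do not depend on $k$. Lemma \ref{lem:amp} gives $w$ and \eqref{chain:growth}. By finite speed of propagation, $B$ stays supported in $|x-x_*|\le t$, and so $w$ is supported in $|x-x_*|\le2t$.

It remains to locate the frequencies of $G(t_{k-1})$. Let $u=v+w$. Split $G=G^1+G^2$ into the solutions with velocity $u$ that start from $1_{\mathcal Z_k}(D)G(t_k)$ and from the rest. Then $\norm{G^1}\le CN^A$ and $\norm{G^2}\le C$. Set $L=\lceil(\log N)^2\rceil$.

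We use the following fact. If two frequency sets $\Sigma,\Sigma'$ are at distance at least $K$, then for all $m$
\begin{equation}\label{pseudo}
\norm{1_\Sigma(D)\big(u\times1_{\Sigma'}(D)B\big)}\le C_mK^{-m}\norm{\nabla^mu}_{L^\infty}\norm B .
\end{equation}
Indeed, one may subtract from $u$ its smooth truncation to frequencies below $K/2$. If the sets are separated by $K$ in the coordinate $\omega\cdot\xi$, then $\nabla$ may be replaced by $\partial_\omega$.

\emph{Step 2: frequencies along $\omega$.} Let $y_l(t)$ be the norm of the part of $G^1(t)$ with frequencies $|\omega\cdot\xi|>N+lN^{1.005}$. It vanishes at $t_k$. We have $\norm{\partial_\omega^mu}_{L^\infty}\le C_mN^m$ for $m\ge1$. Duhamel's formula and \eqref{pseudo} thus give, for $1\le l\le L$ and every $M$,
\[
y_l(t)\le\int_{t_k}^t\norm u_{L^\infty}y_{l-1}+C_MN^{-M}.
\]
With $S=\int_{t_k}^{t_{k-1}}\norm u_{L^\infty}\le C\log N$, iteration yields
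\[
y_L\le CN^A\frac{S^L}{L!}+C_Me^SN^{-M}\le1 .
\]

\emph{Step 3: frequencies across $\omega$.} Let $\alpha=N^{-1/20}$, let $\xi_\perp$ be the component of $\xi$ orthogonal to $\omega$, and set
\[
\Sigma_l\bydef\{|\xi_\perp|>\alpha|\xi|+2l\rho^{-2}\},\qquad Y_l\bydef\sup_{[t_*+1/N,\,t_{k-1}]}\norm{1_{\Sigma_l}(D)G^1}.
\]
We have $\norm{G^1(t_*+1/N)}\le C$, and $w=w^1$ after that time. The distance between $\Sigma_l$ and $\Sigma_{l-1}^c$ is at least $\rho^{-2}$. Apply $1_{\Sigma_l}(D)$ to the first form of \eqref{half}. By \eqref{pseudo}, we may replace $B$ by $1_{\Sigma_{l-1}}(D)B$ in the source, with an error $O(N^{-1})$. We bound the terms in $E$ and $v$ by \eqref{H1}, and the term in $w^1$ by Lemma \ref{lem:Kato}. This gives
\[
Y_l\le C+\Big(\frac14+C(\rho/\alpha)^{1/2}(\log N)^2\Big)Y_{l-1}\le C+\frac12Y_{l-1}.
\]
Therefore $Y_L\le2C+2^{-L}CN^A\le C'$.

By Steps 2 and 3, the part of $G(t_{k-1})$ with frequencies outside the set
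\[
\big\{|\omega\cdot\xi|\le N^{1.01},\ |\xi_\perp|\le\alpha|\xi|+2L\rho^{-2}\big\}
\]
has norm at most $C$. On this set, $|\xi_\perp|\le N^{0.99}$ and $|\xi|\le N^{1.98}$. Since $\omega_{k-1}\perp\omega$, the set lies in $\mathcal Z_{k-1}$. By \eqref{chain:growth}, the relative error is at most $CN^{61-A}\le N_{k-1}^{-A}$. The claim is proved.

\emph{Step 4: the limit.} Fix a large $k_0$ and set $t_0=1/k_0$. Let $B^0\ne0$ be smooth, divergence-free and supported in the unit ball. For large $n$, the field $(0,B^0(n(x-x_*)))$ is $n$-localized. Starting from it at time $t_n$, apply the claim repeatedly until time $t_0$. Normalize the solution $G^{(n)}$ to have norm $1$ at that time. By \eqref{chain:growth},
\begin{equation}\label{chain:decay}
\sup_{[t_k,t_{k-1}]}\norm{G^{(n)}}\le CN_k^{61}N_{k-1}^{61-A}\le N_k^{-1},\qquad k_0+2\le k\le n .
\end{equation}
On each interval $[t_k,t_{k-1}]$, the velocity depends continuously on finitely many parameters, which range in a compact set. Along a diagonal subsequence, the velocities converge there in $C^1_tH^m$ for all $m$, and $G^{(n)}(t_k)$ converges weakly for every $k$. The limits $w$ and $G$ solve \eqref{MO} for $t>0$ with velocity $v+w$.

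The bounds \eqref{w:small} and \eqref{chain:decay} pass to the limit. They give (1), (2), (3) and $G(0)=0$, provided that $k_0$ is large. At time $t_0$, the supports are bounded, so $\hat B^{(n)}$ and $\partial_t\hat B^{(n)}$ converge locally uniformly. Most of the energy lies in the bounded set $\mathcal Z_{k_0}$, so $G(t_0)\ne0$ by dominated convergence. If $B$ vanished identically, so would $\nabla\times E$, and hence $E$. This proves (4).
\end{proof}

\begin{proposition}\label{prop:nondeg}
Let $(v,\bar F)$ be a state satisfying \eqref{tame}. For all $s,q$ and $\eta>0$, there is a non-degenerate state $(u,F)$ with the same initial data such that
\[
d_{s,q}+\norm{F-\bar F}_{L^\infty L^2}+\norm{\Res-\bar\Res}_\X\le\eta .
\]
Moreover, $j-\bar j\in L^2(\R^+;L^2)$ and $u-v\in C_b(\R^+;H^{s'})$ for all $s'<\frac32$.
\end{proposition}

\begin{proof}
List the cylinders $\mathcal Q_i=(0,\tau_i)\times D_i$ with rational height, center and radius, and let $s\le s_i\uparrow\frac32$. We treat the cylinders one at a time. Let $(u,F)$ be the state obtained before stage $i$. If $B\not\equiv0$ on $\mathcal Q_i$, we change nothing.

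Otherwise, choose $x_*\in D_i$ different from the points used earlier, and apply Lemma \ref{lem:chain} to $v$ with exponent $s_i$. Take $t_0\le2^{-i}$ so small that the cone $\{|x-x_*|\le2t,\ 0<t\le t_0\}$ lies in $\mathcal Q_i$ and misses the earlier cones. In this cone, $B=0$ and $u=v$. Hence $F$ and $G$ both solve \eqref{MO} with velocity $u+w$, and the current of $F$ is unchanged. Extend $G$ to $t\ge t_0$ by solving the same system, and pass to the state $(u+w,F+\kappa G)$ with $\kappa>0$. Its magnetic field is not zero on $\mathcal Q_i$.

Choose $w$ and then $\kappa$ so small that the increments of $u$ in $L^\infty H^{s_i}\cap L^2H^{s_i}$, of $F$ in $L^\infty L^2$, of $j$ in $L^2L^2$ and of $\Res$ in $\X$ are at most $2^{-i-3}\eta$. This is possible by \eqref{res:cont}. Require also that, for $l<i$, the increment of $B$ in $L^2(\mathcal Q_l)$ be at most $2^{-i-1}$ times the norm that $B$ had there after stage $l$. The states then converge. The sum defining the velocity is locally finite for $t>0$, so the limit is a state. It has the required properties.
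\end{proof}

\section{Global weak solutions}\label{sec:proofs}

\subsection{The iteration}

\begin{proposition}\label{prop:step}
Let $(u,F)$ be a non-degenerate state, and let $(\m,\RR)\in C_c^\infty((0,\infty)\times\R^3)$ with $\RR$ symmetric. For all $s,q$ and $\eta>0$, there is a modification $(u',F')$ such that
\begin{gather*}
d_{s,q}\le\eta,\qquad\norm{\Res'-\Res+\partial_t\m+\div\RR}_\X\le\eta,\\
\norm{(F'-F)(t)}^2\le C_0\norm{(\m,\RR)(t)}_{L^1}+\eta\qquad\text{for all }t\ge0,
\end{gather*}
where $C_0$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $\omega$ range over the $18$ unit vectors $\pm e_i$ and $(\pm e_i\pm e_l)/\sqrt2$, $i<l$. The linear map $(a_\omega)\mapsto(\sum a_\omega\omega,\sum a_\omega\,\omega\otimes\omega)$ is onto the pairs formed by a vector and a symmetric matrix. It sends $(1,\dots,1)$ to $(0,6\id)$. Let $(L_\omega)$ be a linear right inverse.

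Choose $\mu\in C_c^\infty((0,\infty)\times\R^3)$ with $\mu\ge|(\m,\RR)|$ and with $\int\mu\,dx$ uniformly close to $\norm{(\m,\RR)(t)}_{L^1}$. For a large absolute constant $C$, the functions $a_\omega=C\mu-L_\omega(\m,\RR)$ lie between $0$ and $2C\mu$. They satisfy
\[
\sum_\omega\omega\,(\partial_t+\partial_\omega)a_\omega=-\partial_t\m-\div\RR+6C\nabla\mu .
\]
For $y\in r\mathbb Z^3$, set $\gamma_{\omega,y}(t)=y+t\omega$ and $a_{\omega,y}(t)=r^3a_\omega(t,\gamma_{\omega,y}(t))$. Finitely many of these functions are nonzero. As $r\to0$, the Riemann sums $\sum_ya_{\omega,y}(t)$ converge uniformly to $\int a_\omega\,dx$. By Lemma \ref{lem:X},
\[
\sum_{\omega,y}\dot a_{\omega,y}\,\omega\,\delta_{\gamma_{\omega,y}}\to-\partial_t\m-\div\RR\qquad\text{in }\X .
\]
Fix a small $r$, and apply Proposition \ref{prop:beam} to these rays one after another, with small enough errors. Each time, take for $H$ the sum of the previous increments of $F$. The total increment satisfies $\norm{F'-F}^2\le2\sum a_{\omega,y}+\eta/2$, and the result follows.
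\end{proof}

\begin{proposition}\label{prop:approx}
Let $(v,\bar F)$ be a state satisfying \eqref{tame}, with $\bar j\in L^2(\R^+;L^2)$ and $\bar\Res\in\X$. For all $s,q$ and $\eta>0$, there is a weak solution $(u,F)$ with the same initial data that satisfies \eqref{reg} and
\[
d_{s,q}\le\eta,\qquad\norm{F-\bar F}_{L^\infty L^2}\le C\norm{\bar\Res}_\X^{1/2}+\eta ,
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $\eta_n=4^{-n}\eta_0$ with $\eta_0$ small, and let $s\le s_n\uparrow\frac32$ and $q\le q_n\uparrow2$. Let $0\le\zeta_n\le1$ be a continuous cutoff equal to $1$ on $[0,n]$ and to $0$ after $n+1$. Proposition \ref{prop:nondeg} gives a non-degenerate state $(u_1,F_1)$ within $\eta_0$ of $(v,\bar F)$. Its residual has a representation $\mathsf r_1=(\m_1,\RR_1)$ of norm at most $\norm{\bar\Res}_\X+2\eta_0$.

Suppose that $(u_n,F_n)$ and a representation $\mathsf r_n$ of its residual are given. Since $\mathsf r_n$ is continuous in $L^1$ and vanishes at $t=0$, we can approximate $\zeta_n\mathsf r_n$ within $\eta_n$ in $L^\infty L^1$ by a smooth pair with compact support in $(0,\infty)\times\R^3$. Apply Proposition \ref{prop:step} to that pair, with $s_n$, $q_n$ and $\eta_n$. We obtain a non-degenerate state $(u_{n+1},F_{n+1})$, at distance $d_{s_n,q_n}\le\eta_n$ from the previous one, and a representation $\mathsf r_{n+1}$, such that
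\begin{gather*}
\norm{\mathsf r_{n+1}(t)}_{L^1}\le(1-\zeta_n(t))\norm{\mathsf r_n(t)}_{L^1}+3\eta_n,\\
\norm{(F_{n+1}-F_n)(t)}^2\le C_0\zeta_n(t)\norm{\mathsf r_n(t)}_{L^1}+C\eta_n .
\end{gather*}
In particular, all $\mathsf r_n$ have norm at most $\norm{\bar\Res}_\X+3\eta_0$, and $\norm{\mathsf r_{n+1}(t)}_{L^1}\le3\eta_n$ for $t\le n$.

For fixed $t$, we have $\zeta_n(t)=0$ if $n\le t-1$, and $\norm{\mathsf r_n(t)}_{L^1}\le3\eta_{n-1}$ if $n\ge t+1$. At most two values of $n$ remain. Hence
\[
\sum_n\norm{(F_{n+1}-F_n)(t)}\le C\norm{\bar\Res}_\X^{1/2}+C\eta_0^{1/2},
\]
and the series converges uniformly on bounded time intervals.

For all $s'<\frac32$ and $q'\in[\frac32,2)$, the differences $u_n-v$ converge in $L^\infty H^{s'}$ and in $L^2H^s$, and the currents converge in $L^2(L^2+L^{q'})$. These convergences allow us to pass to the limit in \eqref{MO} and in the residual, written by means of \eqref{Poynting}. Since $\mathsf r_n\to0$ locally uniformly in time, the limit is a weak solution. It satisfies the stated bounds if $\eta_0$ is small.
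\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Let $\bar F$ solve \eqref{MO} with velocity $v$ and data $(E_0,B_0)$. Then $(v,\bar F)$ is a state, \eqref{tame} holds, and $\bar j\in L^2L^2$ by \eqref{growth2}. The residual belongs to $L^\infty L^1$. By \eqref{Poynting}, it can also be written as $\partial_t\m+\div\RR$ with $(\m,\RR)\in C_b(\R^+;L^1)$. For a smooth cutoff $\zeta(t)$ with compact support and equal to $1$ near $0$,
\[
\bar\Res=\zeta\bar\Res+\dot\zeta\,\m+\partial_t\big((1-\zeta)\m\big)+\div\big((1-\zeta)\RR\big).
\]
So $\bar\Res\in\X$ by Lemma \ref{lem:X}, and Proposition \ref{prop:approx} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
We construct a state with the given data, a small residual and almost the right energy. For $0<\lambda_0<\nu/2$, set $\lambda(t)=\lambda_0(1-e^{-t})$ and $S(t)=e^{\lambda(t)\Delta}$. Consider the regularized system
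\begin{equation}\label{Leray}
\partial_tz=(\nu-\dot\lambda)\Delta z-S\PP h,\qquad h=v\cdot\nabla v-\bar j\times\bar B,\qquad v=Sz,\qquad z(0)=u_0,
\end{equation}
where $\bar F$ solves \eqref{MO} with velocity $v$ and data $(E_0,B_0)$.

If $\lambda$ is replaced by $\lambda+1/n$, the nonlinear terms are locally Lipschitz on $L^2$. Testing by $z$ and $\bar F$ gives
\begin{equation}\label{energy:reg}
\frac12\norm{(z,\bar F)(t)}^2+\int_0^t\big((\nu-\lambda_0)\norm{\nabla z}^2+\norm{\bar j}^2\big)\le\frac12\norm{(u_0,E_0,B_0)}^2 .
\end{equation}
So there is a global solution $(z_n,\bar F_n)$. Since $\lambda(t)\ge c\lambda_0\min(t,1)$, the velocities $v_n$ obey \eqref{tame} uniformly in $n$. Also, $\partial_tz_n$ is bounded in $L^2_{\rm loc}H^{-2}$. Along a subsequence, $z_n(t)\rightharpoonup z(t)$ locally uniformly in $t$. Then $v_n\to v=Sz$ pointwise for $t>0$, with all spatial derivatives.

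Let $\bar F$ solve \eqref{MO} with velocity $v$. As $t^{-3/4}$ is integrable near $0$, dominated convergence gives $(v_n-v)\times\bar B\to0$ in $L^1_{\rm loc}L^2$. By \eqref{growth}, $\bar F_n\to\bar F$ in $L^\infty_{\rm loc}L^2$, and hence $\bar j_n\to\bar j$ in $L^1_{\rm loc}L^2$. The limit therefore satisfies \eqref{Leray} and \eqref{energy:reg}. Weak continuity and \eqref{energy:reg} imply that $z(t)$, and hence $v(t)$, tends to $u_0$ in $L^2$ as $t\to0$.

Differentiating $v=Sz$, we find
\[
\partial_tv-\nu\Delta v=-S^2\PP h .
\]
It follows that $v\in C^1((0,\infty);H^m)$ for all $m$. Moreover, $\norm v_{L^\infty}\le C\lambda^{-1/4}\norm{\nabla z}$, so $(v,\bar F)$ is a state. Its residual is
\[
\bar\Res=(\id-S^2)h=-\int_0^{2\lambda_0}\Delta e^{\mu\Delta}\big(1_{\{\mu<2\lambda(t)\}}h\big)\,d\mu .
\]
By \eqref{energy:reg}, the norm of $h$ in $L^2(\R^+;L^1)$ is bounded in terms of $\nu$ and the initial energy. Lemma \ref{lem:X} gives $\norm{\bar\Res}_\X\le C\lambda_0^{1/4}$.

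Apply Proposition \ref{prop:approx} with $s=1$ and $q=q_0$, and set $j^\flat=\bar j$. Since $S$ is a contraction on $L^2$, \eqref{energy:reg} also holds with $v$ in place of $z$. This yields \eqref{energy:eps} and the bound on $j^\sharp$, once $\lambda_0$ and $\eta$ are small enough.

Finally, fix a smooth divergence-free $w\ne0$ with compact support in $(0,\infty)\times\R^3$. By \eqref{small}, the same argument applies to the modification of $(v,\bar F)$ by $\kappa w$, for every small $\kappa$. It gives solutions whose velocities are arbitrarily close to $v+\kappa w$. Infinitely many of these are distinct.
\end{proof}

\appendix
\section{On a local smoothing estimate}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:Kato}]
We pass to the frame moving with the ray, which we place at the origin. Let $\phi(\xi)=|\xi|-\omega\cdot\xi$. By duality, it suffices to show that
\[
\int_\R\int_{|x|\le\rho}\big|e^{-it\phi(D)}f\big|^2\,dx\,dt\le\frac{C\rho}\alpha\norm f^2
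\]
whenever $\hat f$ is supported in $\Sigma$. There $|\nabla\phi|\ge\alpha$, so $\Sigma$ splits into six sets on which $\pm\partial_i\phi\ge\alpha/2$. Suppose, for instance, that $\partial_1\phi\ge\alpha/2$ on the support of $\hat f$. Since $\phi$ is convex, the map $\xi\mapsto(\phi(\xi),\xi_2,\xi_3)$ is injective on this set, with Jacobian at least $\alpha/2$. For each fixed $x_1$, Plancherel's theorem in $(t,x_2,x_3)$ gives
\[
\iiint\big|e^{-it\phi(D)}f\big|^2\,dt\,dx_2\,dx_3=C\int\frac{|\hat f|^2}{\partial_1\phi}\,d\xi\le\frac C\alpha\norm f^2 .
\]
Integrating over $|x_1|\le\rho$ completes the proof.
\end{proof}

\end{document}
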